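# From C\*-simplicity to selflessness: rapid decay, quantitative exactness, and quasitraces

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is open whether the reduced C\*-algebra of every C\*-simple group is selfless. We prove that it is whenever operator norms in the group algebra can be approximated on balls of moderate size. This covers all C\*-simple groups with rapid decay. It also covers all finitely generated C\*-simple groups that are exact with polynomial control, have finite Assouad–Nagata dimension, or have Hilbert space compression greater than 1/2. For every C\*-simple group, with no further hypothesis, we prove that the canonical trace is the only normalized 2-quasitrace.

## 1. Introduction

All groups are countable and discrete. A nontrivial group $G$ is *C\*-simple* if $C^*_r(G)$ is simple. Following Robert [R1], $C^*_r(G)$ with its canonical trace $\tau$ is *selfless* if its diagonal embedding in an ultrapower extends to a trace-preserving embedding of a nontrivial reduced free product $C^*_r(G)*D$. Selflessness implies simplicity, strict comparison, stable rank one, and uniqueness of the normalized 2-quasitrace [R1, Theorem 3.1].

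The following is Problem XCI of [STW]. The recent survey [KE] lists it as one of the main open questions of the subject.

> **Problem.** Is $C^*_r(G)$ selfless for every C\*-simple group $G$?

### Previous results

Amrutam, Gao, Kunnawalkam Elayavalli and Patchell [AGKP] proved selflessness for acylindrically hyperbolic groups with trivial finite radical and rapid decay. Ozawa [O2] proved it for groups with a topologically free extreme boundary, and for groups with his property $\mathrm P_{\mathrm{PHP}}$. This removed rapid decay from [AGKP], as did Yang's construction of extreme boundaries [Y].

Vigdorovich [V] settled the Problem for linear groups. Later work treats classes of weakly hyperbolic groups [W], groups acting on exotic buildings [EB], and C\*-simple groups with a faithful extreme boundary [Ho]. Robert [R2] showed that strict comparison by the trace implies selflessness for infinite-dimensional simple unital monotracial algebras. Barnett, Gondek and Kalantar [BGK] proved that finitely generated groups with rapid decay and trivial amenable radical are C\*-simple.

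The selflessness results for groups listed above use dynamics supplied by a particular geometry. Here the only dynamical input is C\*-simplicity itself.

### Results

A *length function* is a map $|\cdot|\colon G\to[0,\infty)$ with $|1|=0$, $|g^{-1}|=|g|$ and $|gh|\le|g|+|h|$. It is *proper* if its balls $B_r=\{g:|g|\le r\}$ are finite.

Say that a metric space $X$ has *polynomial property A* if for each $\eta>0$ there is $C$ such that, for all large $r$, some positive definite kernel $k$ on $X$ satisfies
$$k(x,x)=1,\qquad |1-k(x,y)|\le\eta\ \text{ if }d(x,y)\le r,\qquad k(x,y)=0\ \text{ if }d(x,y)>r^C.$$
For a finitely generated group, this condition with an arbitrary finite bound in place of $r^C$ is equivalent to exactness [O1].

The space $X$ has *compression greater than $1/2$* if there are a map $\varphi$ to a Hilbert space and constants $\alpha>1/2$ and $C$ such that
$$C^{-1}d(x,y)^\alpha-C\le\|\varphi(x)-\varphi(y)\|\le Cd(x,y)+C .$$

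**Theorem A.** *Let $G$ be C\*-simple, and suppose that one of the following holds.*

*(a) For some length function and constants $C$ and $0<\theta<1$, we have $\|\lambda(f)\|\le e^{Cr^\theta}\|f\|_2$ for all $r\ge1$ and all finitely supported $f$ with support in $B_r$.*

*(b) $G$ acts isometrically on a metric space $X$ that has polynomial property A or compression greater than $1/2$, and for some $o\in X$ and $C$ we have $\#\{g:d(o,go)\le r\}\le e^{Cr}$ for all $r\geq1$.*

*Then $C^*_r(G)$ is selfless. In particular it has strict comparison and stable rank one.*

Both hypotheses pass to arbitrary subgroups. Condition (a) is much weaker than rapid decay, for which see [Ch]. Every finitely generated group satisfies its inequality with $\theta=1$, so any saving in the exponent suffices.

In (b), the counting bound holds for every proper action on a connected graph of bounded degree, such as a Cayley graph. Polynomial property A holds for:

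- spaces of finite asymptotic dimension with polynomial control, including spaces of finite Assouad–Nagata dimension (see §6);
- in particular, buildings of every Coxeter type, by [DySc] and the observation in [AN];
- finite-dimensional CAT(0) cube complexes, by the explicit functions in [BCGNW].

No cocompactness, irreducibility, or contracting element is required. Combining (a) with [BGK] gives a complete answer under rapid decay.

**Corollary B.** *Let $G$ be a nontrivial finitely generated group with rapid decay. Then $C^*_r(G)$ is selfless if and only if the amenable radical of $G$ is trivial.*

Theorem A follows from a more general criterion. Let $H$ be a group with a proper length function, and let $P_r$ be the projection of $\ell^2H$ onto $\ell^2B_r$. For $0<\eta<1$, let $R_\eta(r)$ be the least integer $R\ge r$ such that
$$\|\lambda(f)\|\le\|P_R\lambda(f)P_R\|+\eta\,\|\lambda(|f|)\|\qquad\text{whenever }\operatorname{supp}f\subset B_r.\tag{1}$$
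This number is always finite, by Dini's theorem on the unit sphere of $\ell^2B_r$. Call the length function *moderate* if, for every $\eta$,
$$\liminf_{\ell\to\infty}\ \Big(\log\big|B_{2R_\eta(R_\eta(\ell)^2)}\big|\Big)^{1/\ell}\le1.\tag{2}$$

**Theorem C.** *Let $G$ be C\*-simple. If every finite subset of $G$ lies in a subgroup with a moderate length function, then $C^*_r(G)$ is selfless.*

Thus a finitely generated counterexample to the Problem would satisfy $R_\eta(R_\eta(\ell)^2)\ge e^{c\ell}$ in the word metric, for some $\eta,c>0$ and all large $\ell$.

We do not solve the Problem in full. However, one of its consequences holds unconditionally.

**Theorem D.** *For every C\*-simple group $G$, the canonical trace is the only normalized 2-quasitrace on $C^*_r(G)$.*

This was known for exact groups, by Haagerup's theorem [H], and for groups already known to be selfless. Together with [R2], it shows that a simple reduced group C\*-algebra is selfless as soon as it has strict comparison with respect to its 2-quasitraces.

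### Method

As in [O2], we look for an element of the group algebra that is close to $T+T^*$, where $T^*\lambda_hT=\tau(\lambda_h)1$. The main new ingredient is Proposition 3, which gives *every* nonamenable group a quantitative substitute for an extreme boundary. It is built from an approximate top eigenvector of a suitably chosen convolution operator. A random sample then plays ping-pong, up to a small operator-norm error, on a very large ball. Condition (2) is used once, in a union bound over that ball.

## 2. Preliminaries

We write $\lambda_g\delta_t=\delta_{gt}$ and $\lambda(f)=\sum_g f(g)\lambda_g$. Bounded functions on a group act on its $\ell^2$-space by multiplication. An operator has *propagation at most $\rho$* if its $(y,t)$ entry vanishes whenever $|yt^{-1}|>\rho$. We often use the fact that $\|M\|\le\|M'\|$ if $|M(y,t)|\le M'(y,t)$ for all $y,t$.

Let $G$ be nontrivial and put $\mathcal A=C^*_r(G)$. Let $\mathcal S$ be the reduced free product of $(\mathcal A,\tau)$ with $C[-2,2]$ and its semicircle law, and let $\mathbf s\in\mathcal S$ be the semicircular generator. The following criterion comes from Ozawa [O2]. Both statements, in this form, are in [R2, §2.1 and the proof of Theorem 1.1].

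**Fact 1.** *(i) If $\Theta$ is a unital representation of $\mathcal A$ and $T^*\Theta(b)T=\tau(b)1$ for all $b\in\mathcal A$, then $\Theta$ extends to a representation of $\mathcal S$ sending $\mathbf s$ to $T+T^*$.*

*(ii) If the diagonal embedding of $\mathcal A$ in an ultrapower $\mathcal A^{\mathcal U}$ extends to a $*$-homomorphism $\mathcal S\to\mathcal A^{\mathcal U}$, then $\mathcal A$ is selfless.*

We also use Chernoff's inequality. If $X_1,\dots,X_n$ are independent, take values in $[0,M]$, and satisfy $\sum_k\mathbb EX_k\le v$, then
$$\mathbb P\Big(\sum_k X_k>2v\Big)\le e^{-v/(3M)}.\tag{3}$$

Apart from nonamenability, the next lemma is all that we need from C\*-simplicity.

**Lemma 2.** *Let $G$ be C\*-simple and let $F\subset G$ be finite. There is $U\subset G$ such that:*

*(i) $hU\cap U=\emptyset$ for $h\in F\setminus\{1\}$;*

*(ii) for every $\delta>0$ there is a finite list $z_1,\dots,z_d\in G$ with $\#\{i:z_it\notin U\}\le\delta d$ for all $t\in G$.*

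*Proof.* By [KK], $G$ has a minimal, strongly proximal, topologically free action on a compact space $X$. Choose a nonempty open set $O$ with $hO\cap O=\emptyset$ for $h\in F\setminus\{1\}$. Choose $\varphi\in C(X)$ with $0\le\varphi\le1_O$ and $\max\varphi=1$.

The orbit closure of every probability measure $\nu$ contains all Dirac masses, so $\sup_g\int\varphi(gx)\,d\nu(x)=1$. By Hahn–Banach, some convex combination of the functions $x\mapsto\varphi(gx)$ exceeds $1-\delta$ everywhere. We may take the weights rational, which gives the list. Fix $x_0\in X$ and put $U=\{t:tx_0\in O\}$. ∎

## 3. An approximate boundary for every nonamenable group

**Proposition 3.** *Let $H$ be a nonamenable group with a proper length function. Let $\Sigma\subset H$ be finite and symmetric, with $1\in\Sigma$. There are constants $C\ge1$ and $c,\eta_0>0$ such that the following holds for $0<\eta\le\eta_0$ and all large $\ell$.*

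*There is a probability measure $m$ on $B_{R_\eta(\ell)}$, and for each $u\in\operatorname{supp}m$ there are a set $Y_u\subset H$ and a function $\chi_u\colon H\to[1,\infty)$, with these properties.*

*(i) For every $t\in H$,*
$$\sum_um(u)\chi_u(ut)\le C,\qquad\sum_{u:\ ut\notin Y_u}m(u)\chi_u(ut)\le C\eta .$$

*(ii) If $u_1,\dots,u_N$ are independent with law $m$, then with probability at least $1-CN^2e^{-c\ell}$,*
$$Y_{u_k}\cap\Sigma Y_{u_l}=\emptyset\quad\text{for all }k\ne l,\qquad\sum_{k=1}^N\frac1{\chi_{u_k}(y)}\le64\quad\text{for all }y\in H.$$

In a free group, one should picture $Y_u$ as the set of words sharing a long prefix with $u$. The weight $\chi_u(y)$ measures how badly $y$ fails to lie in $Y_u$.

*Proof.* **Step 1: a convolution operator.** Let $\mathcal M$ be the set of symmetric probability measures on $B_\ell\setminus\Sigma$, and put
$$\rho=\min_{\mu\in\mathcal M}\|\lambda(\mu)\|.$$
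By Kesten's theorem, some finitely supported symmetric probability measure $\mu_0$ has $\rho_0:=\|\lambda(\mu_0)\|<1$. Say $\operatorname{supp}\mu_0\subset B_{\ell_0}$ with $\ell_0\geq 1$, and put $j=\lfloor\ell/\ell_0\rfloor$. For large $\ell$ we have $\mu_0^{*j}(\Sigma)\le|\Sigma|\rho_0^j\le1/2$. Conditioning $\mu_0^{*j}$ on the complement of $\Sigma$ gives an element of $\mathcal M$. Hence, for some $c>0$ and all large $\ell$,
$$0<\rho\le2\rho_0^j\le e^{-c\ell}.$$
Let $\mu_*\in\mathcal M$ attain $\rho$.

Put $R=R_\eta(\ell)$, and assume $\eta\le1/100$. For $\mu\in\mathcal M$ and $\nu\in\operatorname{Prob}(B_R)$, define
$$a_\mu=\frac{1_\Sigma}{10|\Sigma|}+\frac\mu\rho,\qquad\Phi(\mu,\nu)=\sum_{s,u}a_\mu(s)\sqrt{\nu(u)\nu(su)}.$$
The function $\Phi$ is continuous, affine in $\mu$ and concave in $\nu$. By the minimax theorem it has a saddle point $(\mu,\nu)$:
$$\Phi(\mu,\nu')\le\Lambda:=\Phi(\mu,\nu)\le\Phi(\mu',\nu)\qquad\text{for all }\mu',\nu'.$$
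Write $a=a_\mu$, $L=\lambda(a)$ and $\xi=\sqrt\nu$. Since $a$ is symmetric, $(L\zeta)(u)=\sum_sa(s)\zeta(su)$.

The matrix $P_RLP_R$ is symmetric with nonnegative entries. The first saddle inequality therefore gives
$$\Lambda=\|P_RLP_R\|,\qquad P_RL\xi=\Lambda\xi .$$
We have $\|L\|\ge\|\lambda(\mu)\|/\rho\ge1$ and $\Lambda\le\Phi(\mu_*,\nu)\le1.1$. For large $\ell$ we have $\Sigma\subset B_\ell$, so (1) gives $\Lambda\ge(1-\eta)\|L\|$. Thus
$$0.99\le\Lambda\le1.1,\qquad\|L\|<\Lambda':=(1+2\eta)\Lambda.\tag{4}$$

Put $\phi(s)=\sum_u\xi(u)\xi(su)$, so that $\phi(s)=\phi(s^{-1})\le1$. By the second saddle inequality, $\mu$ is supported on the points where $\phi$ attains its minimum over $B_\ell\setminus\Sigma$. That minimum is at most $\langle\lambda(\mu_*)\xi,\xi\rangle\le\rho$. Hence
$$\phi(s)\le\rho\qquad(s\in\operatorname{supp}\mu).\tag{5}$$

**Step 2: the measure $m$.** For $u\in\operatorname{supp}\nu$, define
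$$\pi_u(s)=\frac{a(s)\xi(su)}{\Lambda\,\xi(u)},\qquad I_u=\{s\in\operatorname{supp}\mu:\xi(su)\ge\xi(u)\}.$$
The eigenvector equation says that $\pi_u$ is a probability measure on $\operatorname{supp}a$. The average of these measures is
$$\bar\pi(s):=\sum_u\nu(u)\pi_u(s)=a(s)\phi(s)/\Lambda .$$
For $s\in I_u$, (5) gives $\bar\pi(s)\le\rho\,a(s)/\Lambda\le\rho\,\pi_u(s)$. Therefore
$$\bar\pi(I_u)\le\rho.\tag{6}$$

In contrast, $\pi_u(I_u)$ is often large. Indeed, $\bar\pi(\Sigma)\le1/(10\Lambda)\le1/5$. The weight $\nu(u)\pi_u(s)=a(s)\xi(u)\xi(su)/\Lambda$ is invariant under the involution $(u,s)\mapsto(su,s^{-1})$. If this weight is positive and $s\in\operatorname{supp}\mu$, then $s\in I_u$ or $s^{-1}\in I_{su}$. Hence $\sum_u\nu(u)\pi_u(I_u)\ge2/5$, and so
$$\nu\{u:\pi_u(I_u)\ge1/4\}\ge3/20 .$$

For $h\in\Sigma$ we have
$$(L\xi)(hu)\ge\frac{\xi(u)}{10|\Sigma|}.\tag{7}$$
Also $\|(1-P_R)L\xi\|^2\le\|L\|^2-\Lambda^2\le7\eta$, by (4). So (7) gives $\nu\{u:hu\notin B_R\}\le700|\Sigma|^2\eta$. If $\eta_0$ is small enough in terms of $|\Sigma|$, the set
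$$W=\{u\in\operatorname{supp}\nu:\ \pi_u(I_u)\ge1/4,\ \Sigma u\subset B_R\}$$
therefore has $\nu(W)\ge1/10$. Let $m$ be $\nu$ conditioned on $W$.

For $u\in W$, the left side of (7) equals $\Lambda\xi(hu)$. With $C_1=1210|\Sigma|^2$ we obtain
$$m(u)\le C_1\nu(hu)\qquad(u\in W,\ h\in\Sigma).\tag{8}$$
In particular $\Sigma W\subset\operatorname{supp}\nu$.

**Step 3: recovering $\pi_u$ from the product $ut$.** This step is a form of the Schur test. Choose a strictly positive $\psi_0\in\ell^2H$, and put $\psi=\sum_{j\ge0}(L/\Lambda')^j\psi_0$. The series converges by (4). We have $\psi>0$ and $L\psi\le\Lambda'\psi$. So for each $y\in H$,
$$\Pi_y(s)=\frac{a(s)\psi(sy)}{\Lambda'\psi(y)}$$
is a strictly positive measure on $\operatorname{supp}a$ of total mass at most $1$. For $u\in\operatorname{supp}\nu$, set
$$\chi_u(y)=\sum_{s\in\operatorname{supp}a}\frac{\pi_u(s)^2}{\Pi_y(s)}.$$
By Cauchy–Schwarz,
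$$\|\pi_u-\Pi_y\|_1^2\le\sum_s\frac{(\pi_u(s)-\Pi_y(s))^2}{\Pi_y(s)}\le\chi_u(y)-1.\tag{9}$$
In particular $\chi_u\ge1$. For every $t\in H$, the substitution $v=su$ gives
$$\sum_u\nu(u)\chi_u(ut)\le\frac{\Lambda'}{\Lambda^2}\sum_{u\in H}\sum_sa(s)\nu(su)\frac{\psi(ut)}{\psi(sut)}=\frac{\Lambda'}{\Lambda^2}\sum_v\nu(v)\frac{(L\psi)(vt)}{\psi(vt)}\le\frac{\Lambda'^2}{\Lambda^2}\le1+5\eta .$$
Together with (8), this yields
$$\sum_um(u)\big(\chi_{hu}(hut)-1\big)\le5C_1\eta\qquad(h\in\Sigma,\ t\in H).\tag{10}$$

**Step 4: the sets $Y_u$.** For $u\in W$, define
$$Y_u=\{y\in H:\ \chi_{hu}(hy)\le1+1/400\text{ for all }h\in\Sigma\}.$$
By (10) and Markov's inequality, $m\{u:ut\notin Y_u\}\le2000|\Sigma|C_1\eta$ for every $t$. Writing $\chi_u=1+(\chi_u-1)$ and using (10) with $h=1$ proves both inequalities in (i).

For (ii), consider the random variable
$$Q=\sum_{k\ne l}\ \sum_{h\in\Sigma}\pi_{hu_l}(I_{u_k}).$$
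By (8) and (6), each summand has expectation at most $C_1\rho$. So $Q<1/8$ with probability at least $1-8|\Sigma|C_1N^2\rho$. Assume that $Q<1/8$.

Suppose that $y\in Y_{u_k}\cap hY_{u_l}$, where $k\ne l$ and $h\in\Sigma$. By (9), both $\pi_{u_k}$ and $\pi_{hu_l}$ lie within $1/20$ of $\Pi_y$ in $\ell^1$. Then $\pi_{hu_l}(I_{u_k})\ge1/4-1/10>1/8$, a contradiction.

Finally, the sets $J_k=I_{u_k}\setminus\bigcup_{l\ne k}I_{u_l}$ are pairwise disjoint, and $\pi_{u_k}(J_k)\ge1/4-Q\ge1/8$. For every $y$, Cauchy–Schwarz gives
$$\tfrac1{64}\le\pi_{u_k}(J_k)^2\le\chi_{u_k}(y)\,\Pi_y(J_k).$$
Divide by $\chi_{u_k}(y)$ and sum over $k$. Since $\Pi_y$ has mass at most $1$, this proves (ii). ∎

## 4. Random ping-pong on a large ball

**Proposition 4.** *Let $G$ satisfy the hypotheses of Theorem C. Let $F\subset G$ be finite and symmetric with $1\in F$, and let $0<\varepsilon<1$. Then there exist:*

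- *a subgroup $H\supset F$ with a proper length function;*
- *numbers $0<\eta\le\varepsilon$ and $R\ge1/\varepsilon$ with $F\subset B_R$;*
- *a self-adjoint $x\in\mathbb CH$ with nonnegative coefficients, and a contraction $T$ on $\ell^2H$, both of propagation at most $4R$;*

*such that, with $r=R_\eta(R^2)$ and $P=P_{2r}$,*
$$T^*\lambda_hT=0\quad(h\in F\setminus\{1\}),\qquad\|(T^*T-1)P\|\le\varepsilon,\qquad\|P(x-T-T^*)P\|\le\varepsilon .$$

*Proof.* **Parameters.** Apply Lemma 2 with $\delta=\varepsilon^2/100$. Let $\sigma$ be the uniform distribution on the resulting list, and let $Z$ be its support.

Since $G$ is nonamenable, it has a finitely generated nonamenable subgroup. So we can choose a nonamenable subgroup $H\supset F\cup Z$ with a moderate length function. Replace $U$ by $U\cap H$. Apply Proposition 3 with $\Sigma=Z^{-1}FZ$, obtaining $C,c,\eta_0$. Fix $0<\eta\le\min(\eta_0,\varepsilon)$ such that
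$$2\sqrt{128|Z|C\eta}\le\varepsilon/3 .$$

For large $\ell$, put
$$R=R_\eta(\ell),\qquad r=R_\eta(R^2),\qquad n=\lfloor e^{c\ell/3}\rfloor,\qquad K=n^{3/4}.$$
By (2), there are arbitrarily large $\ell$ for which
$$\log|B_{2r}|\le n^{1/8}.\tag{11}$$
We take $\ell$ large among these values. In particular, $F\cup Z\subset B_R$ and $R\ge1/\varepsilon$.

**The sample.** The index $k$ ranges over $\{\pm1,\dots,\pm n\}$. Choose $z_k$ with law $\sigma$ and $u_k$ with law $m$, all independently. Put
$$s_k=(z_ku_k)(z_{-k}u_{-k})^{-1},\qquad Y_k=z_kY_{u_k},\qquad\chi_k(y)=\chi_{u_k}(z_k^{-1}y).$$
Then $s_{-k}=s_k^{-1}$ and $|s_k|\le4R$. Since $n^2e^{-c\ell}\to0$, Proposition 3(ii) shows that, with probability tending to $1$,
$$Y_k\cap FY_l=\emptyset\quad(k\ne l),\qquad\sum_k\frac1{\chi_k(y)}\le64|Z|\quad(y\in H).\tag{12}$$

Fix $t\in H$. We have $s_kt=z_ku_kt'$, where $t'$ is independent of $(z_k,u_k)$. Lemma 2(ii) and Proposition 3(i) therefore give
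$$\mathbb P(s_kt\notin U)\le\delta,\qquad\mathbb E\big[\chi_k(s_kt)\,1_{\{s_kt\notin Y_k\}}\big]\le C\eta,\qquad\mathbb P\big(\chi_k(s_kt)>K\big)\le C/K .$$
The triples $(s_k,Y_k,\chi_k)$ with $k>0$ are independent, and so are those with $k<0$. Apply (3) to each half. Outside an event of probability at most $6\exp(-c'n^{1/4})$, where $c'>0$ does not depend on $t$ or $\ell$, we have
$$\#\{k:s_kt\notin U\}\le4\delta n,\tag{13}$$
$$\sum_{k:\ s_kt\notin Y_k}\min\big(\chi_k(s_kt),K\big)\le4C\eta n,\tag{14}$$
$$\#\{k:\chi_k(s_kt)>K\}\le4Cn^{1/4}.\tag{15}$$
By (11) and a union bound, for large $\ell$ some sample satisfies (12) and also satisfies (13)–(15) for every $t\in B_{2r}$. Fix such a sample.

**The operators.** Put $p_k=1_{Y_k\cap U}$ and
$$x=\frac1{\sqrt{2n}}\sum_k\lambda_{s_k},\qquad T=\frac1{\sqrt{2n}}\sum_kp_k\lambda_{s_k}.$$
By (12) and Lemma 2(i), for $h\in F$ we have $p_k\lambda_hp_l=0$ unless $k=l$ and $h=1$. Hence $T^*\lambda_hT=0$ for $h\in F\setminus\{1\}$. Also $T^*T$ is multiplication by the function
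$$t\longmapsto\frac1{2n}\#\{k:s_kt\in Y_k\cap U\}.$$
This function is at most $1$ everywhere. By (13), (14) and $\chi_k\ge1$, it is at least $1-2\delta-2C\eta\ge1-\varepsilon$ on $B_{2r}$.

It remains to estimate
$$x-T-T^*=\underbrace{\frac1{\sqrt{2n}}\sum_k(1-p_k)\lambda_{s_k}(1-p_{-k})}_{E}\ -\ \frac1{\sqrt{2n}}\sum_kp_k\lambda_{s_k}p_{-k}.$$
The last term has norm at most $(2n)^{-1/2}$, because the $p_k$ are mutually orthogonal.

Put $D_k=\{y\notin Y_k:\chi_k(y)\le K\}$ and $D_k'=\{y:\chi_k(y)>K\}$. The complement of $Y_k\cap U$ is covered by $Y_k\setminus U$, $D_k$ and $D'_k$. Apply this to both factors $1-p_k$ and $1-p_{-k}$. It follows that the nonnegative matrix $E$ is dominated entrywise by $E_1+E_1^*+E_2+E_2^*+E_3$, where
$$E_1=\frac1{\sqrt{2n}}\sum_k1_{Y_k\setminus U}\lambda_{s_k},\qquad E_2=\frac1{\sqrt{2n}}\sum_k1_{D_k}\lambda_{s_k},\qquad E_3=\frac1{\sqrt{2n}}\sum_k1_{D'_k}\lambda_{s_k}1_{D'_{-k}}.$$

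The summands of $E_1$ have orthogonal ranges, so (13) gives $\|E_1P\|^2\le2\delta$.

For $\zeta\in\ell^2B_{2r}$, Cauchy–Schwarz and (12) give
$$|(E_2\zeta)(y)|^2\le\frac{64|Z|}{2n}\sum_k1_{D_k}(y)\,\chi_k(y)\,|\zeta(s_k^{-1}y)|^2 .$$
Sum over $y$, substitute $y=s_kt$, and use (14). This gives $\|E_2P\|^2\le128|Z|C\eta$.

The matrix $PE_3P$ is symmetric and nonnegative. By (15), its column sums are at most $4Cn^{1/4}/\sqrt{2n}$, and hence so is its norm.

Altogether,
$$\|P(x-T-T^*)P\|\le2\sqrt{2\delta}+2\sqrt{128|Z|C\eta}+\frac{4Cn^{1/4}+1}{\sqrt{2n}},$$
which is at most $\varepsilon$ for large $\ell$. ∎

## 5. Proof of Theorem C

Let $(F_j)_{j\ge4}$ be an increasing sequence of finite symmetric sets that contain $1$ and exhaust $G$. Apply Proposition 4 to $F_j$ and $\varepsilon=1/j$. We obtain $H_j,\eta_j,R_j,r_j,x_j,T_j$. Write $B^j_\rho$ for the balls of $H_j$, and $P^j_\rho$ for the corresponding projections.

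Regard $\ell^2H_j$ as a subspace of $\ell^2G$, and extend $T_j$ by zero. An element of $\mathbb CH_j$ has the same norm on $\ell^2H_j$ as on $\ell^2G$.

The element $x_j$ has nonnegative coefficients and is supported in $B^j_{R_j^2}$. So (1) and Proposition 4 give $\|x_j\|\le2+1/j+\eta_j\|x_j\|$. Hence $\|x_j\|\le3$.

Fix a free ultrafilter $\mathcal U$. On the Hilbert space ultrapower $(\ell^2G)^{\mathcal U}$, consider the diagonal representation $\Theta$ of $\mathcal A$ and the bounded operators $x=(x_j)$ and $T=(T_j)$. Let $\mathcal K$ be the closure of the space of classes of bounded sequences $(\zeta_j)$ such that
$$\operatorname{supp}\zeta_j\subset B^j_{r_j+kR_j}\qquad\text{for some }k\text{ independent of }j .$$
The propagation bounds show that $\mathcal K$ is invariant under $x$, $T$, $T^*$ and $\Theta(\mathcal A)$.

We have $r_j\ge R_j^2$ and $R_j\to\infty$. So for each fixed $k$, these supports eventually lie in $B^j_{2r_j}$. Proposition 4 therefore gives the following exact identities on $\mathcal K$:
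$$x=T+T^*,\qquad T^*\Theta(\lambda_h)T=\tau(\lambda_h)1\quad(h\in G).$$
The second identity extends to all of $\mathcal A$ by linearity and continuity.

Let $Q$ be a noncommutative polynomial in one self-adjoint variable, with coefficients in $\mathbb CG$. By Fact 1(i),
$$\lim_{\mathcal U}\|Q(x_j)P^j_{r_j}\|\le\|Q(x)|_{\mathcal K}\|\le\|Q(\mathbf s)\| .$$
For large $j$ we can write $Q(x_j)=\lambda(f_j)$, with $f_j$ supported in $B^j_{R_j^2}$.

Expand $Q$ as a linear combination of words in group elements and the variable. Let $Q^+$ be obtained by replacing each scalar coefficient by its absolute value. Since $x_j$ has nonnegative coefficients, $\|\lambda(|f_j|)\|\le\|Q^+(x_j)\|$. This is bounded independently of $j$, because $\|x_j\|\le3$. As $\eta_j\to0$, inequality (1) now gives
$$\lim_{\mathcal U}\|Q(x_j)\|\le\|Q(\mathbf s)\| .$$

Thus $Q(\mathbf s)\mapsto(Q(x_j))_j$ is well defined and contractive. It extends to a $*$-homomorphism $\mathcal S\to\mathcal A^{\mathcal U}$ that restricts to the diagonal embedding of $\mathcal A$. By Fact 1(ii), $\mathcal A$ is selfless. ∎

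## 6. Proofs of Theorem A and Corollary B

In case (a), let $H$ be any finitely generated subgroup of $G$, with a word length. It satisfies (a) with a different constant $C$. In case (b), take $H=G$ and $|g|=d(o,go)$.

In both cases, balls grow at most exponentially. It is therefore enough to show that, for each $\eta$, the function $R_\eta(r)$ is bounded by a polynomial in $r$. Then (2) holds and Theorem C applies.

We use the standard power trick, as in [AGKP]. Let $r$ be a large integer, and let $b=\lambda(f)$ with $\operatorname{supp}f\subset B_r$. For $N\geq1$, put $b_N=P_{2Nr}bP_{2Nr}$. Then $(b^*b)^N\delta_1=(b_N^*b_N)^N\delta_1$, so
$$\tau\big((b^*b)^N\big)\le\|(b^*b)^N\delta_1\|\le\|b_N\|^{2N}.\tag{16}$$

**Case (a).** Apply the hypothesis to $(b^*b)^N$. By (16),
$$\|b\|\le\exp\Big(\frac{C(2Nr)^\theta}{2N}\Big)\|b_N\| .$$
For $N=\lceil r^{1/(1-\theta)}\rceil$, the exponent is at most $Cr^{\theta-1}$, which tends to $0$. Since $\|b_N\|\le\|\lambda(|f|)\|$, we get $R_\eta(r)\le2Nr$ for large $r$.

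**Case (b).** Fix $0<\eta<1/3$. We claim that there is $C'$ such that, for large $r$, some positive definite kernel $k$ on $G$ satisfies $k(t,t)=1$ and
$$|1-k(gt,t)|\le\eta\quad(g\in B_{2r},\ t\in G),\qquad M:=\sum_g\sup_t|k(gt,t)|\le\exp(r^{C'}).\tag{17}$$
We pull back a kernel on $X$ along $t\mapsto t^{-1}o$, noting that $d((gt)^{-1}o,t^{-1}o)=|g|$. For polynomial property A, the claim is then immediate.

For compression greater than $1/2$, we follow [GK] and use the kernel $\exp(-\beta\|\varphi(x)-\varphi(y)\|^2)$, with $\beta=\eta/(3Cr)^2$. The first condition in (17) holds, and
$$M\le\sum_{j\ge0}\exp\Big(C(j+1)-\beta\,(C^{-1}j^\alpha-C)_+^2\Big).$$
Since $2\alpha>1$, the $j$-th term is at most $e^{-j}$ once $j$ exceeds a fixed power of $r$. This proves the claim.

Schur multiplication $y\mapsto k\circ y$ is unital and completely positive. For a unit vector $\zeta$, the formula $\omega(y)=\langle(k\circ y)\zeta,\zeta\rangle$ therefore defines a state on $C^*_r(G)$, and $\sum_g|\omega(\lambda_g)|\le M$. Every coefficient of a positive element $y\in\mathbb CG$ has modulus at most $\tau(y)$, so $\omega(y)\le M\tau(y)$. Jensen's inequality and (16) give
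$$\omega(b^*b)\le\omega\big((b^*b)^N\big)^{1/N}\le M^{1/N}\|b_N\|^2 .$$
By entrywise domination, $\|b^*b-k\circ(b^*b)\|\le\eta\|\lambda(|f|)\|^2$.

Take $N=\lceil r^{C'}/\eta\rceil$, so that $M^{1/N}\le1+2\eta$. Taking the supremum over $\zeta$ yields
$$\|b\|^2\le\|b_N\|^2+3\eta\,\|\lambda(|f|)\|^2 .$$
Thus $R_{\sqrt{3\eta}}(r)\le2Nr$. This proves Theorem A. ∎

**Proof of Corollary B.** If the amenable radical is trivial, then $G$ is C\*-simple by [BGK], and Theorem A(a) applies. Conversely, selfless algebras are simple, and C\*-simple groups have trivial amenable radical. ∎

**Finite asymptotic dimension with polynomial control.** We check that this implies polynomial property A, as claimed in the introduction. The assumption is that, for all large $s$, the space $X$ is covered by $D$ families of sets of diameter at most $s^C$, where distinct sets in one family are more than $s$ apart. Finite Assouad–Nagata dimension is the case of a linear diameter bound.

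Define $v_x=\big((1-2d(x,V)/s)_+\big)_V$, indexed by the sets $V$ of the cover. This vector has at most $D$ nonzero coordinates, and
$$\|v_x\|\ge1,\qquad\|v_x-v_y\|\le2\sqrt{2D}\,d(x,y)/s .$$
For $s=r^2$ and large $r$, the kernel $\langle v_x,v_y\rangle/(\|v_x\|\|v_y\|)$ has the required properties.

## 7. Proof of Theorem D

Now $G$ is an arbitrary C\*-simple group, and $\mathcal A=C^*_r(G)$.

A *2-quasitrace* on $\mathcal A$ is the restriction to the corner $\mathcal A_+$ of a map $q\colon M_2(\mathcal A)_+\to[0,\infty)$ that is additive on commuting elements and satisfies $q(y^*y)=q(yy^*)$. It is *normalized* if $q(1_{\mathcal A})=1$.

By [BH], $q$ extends to all matrix algebras over $\mathcal A$. The function $d_q(b)=\lim_jq(b^{1/j})$ is additive on direct sums and monotone under Cuntz subequivalence $\precsim$. On $C^*(1,b)$, the map $q$ is a positive functional, so
$$q(b)=\int_0^\infty d_q\big((b-t)_+\big)\,dt .\tag{18}$$

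The next lemma uses a random subspace on which no small set of coordinates carries much mass. This idea goes back to Kashin.

**Lemma 5.** *Let $b\in\mathcal A$ satisfy $0\le b\le1$ and $\beta:=\tau(b)>0$. There are positive integers $k,d$ with $k/d\ge\beta/800$ such that $1^{\oplus k}\precsim b^{\oplus d}$.*

*Proof.* Choose $b'\in\mathbb CG$ with $\|b-b'\|\le\beta/4$. Let $U$ be given by Lemma 2 for the support of $b'$, and put $p=1_U$. Then $pb'p=\tau(b')p$, and hence
$$pbp\ge(\beta/2)\,p .$$

Put $\alpha=\sqrt\beta/20$. Choose $0<\delta\le\alpha^2$ with $\delta\log(e/\delta)\le\alpha^2/4$. Take $z_1,\dots,z_d$ from Lemma 2(ii). By repeating the list, we may make $d$ as large as we wish. Put $k=\lfloor\alpha^2d\rfloor$, so that $k/d\ge\beta/800$ for large $d$.

Let $\Gamma$ be a $d\times k$ matrix of independent standard real Gaussians. For a set $I$ of rows, let $\Gamma_I$ be the corresponding submatrix. By [DaSz, Theorem II.13], for $v>0$ each of the inequalities
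$$\|\Gamma_I\|\le\sqrt{|I|}+\sqrt k+v,\qquad s_{\min}(\Gamma)\ge\sqrt d-\sqrt k-v$$
fails with probability at most $e^{-v^2/2}$. Here $s_{\min}$ is the least singular value.

Take $v=\alpha\sqrt d$. There are at most $e^{\alpha^2d/4}$ sets $I$ with $|I|\le\delta d$. So for large $d$, some $\Gamma$ satisfies the second inequality and also the first for all these $I$. The isometry $V=\Gamma(\Gamma^*\Gamma)^{-1/2}$ then satisfies
$$\|V_I\|\le\frac{3\alpha}{1-2\alpha}\le\frac{\sqrt\beta}5\qquad\text{whenever }|I|\le\delta d .$$

Consider the isometry $W=\operatorname{diag}(\lambda_{z_1},\dots,\lambda_{z_d})V\in M_{d,k}(\mathcal A)$. With $I(t)=\{i:z_it\notin U\}$, we have
$$\|(1-p)^{\oplus d}W\|=\sup_{t\in G}\|V_{I(t)}\|\le\sqrt\beta/5 .$$
For every unit vector $\zeta$, it follows that
$$\|(b^{1/2})^{\oplus d}W\zeta\|\ge\sqrt{\beta/2}\cdot\frac45-\frac{\sqrt\beta}5\ge\frac{\sqrt\beta}3 .$$
So $W^*b^{\oplus d}W$ is invertible in $M_k(\mathcal A)$, which proves the lemma. ∎

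Let $q$ be a normalized 2-quasitrace. Lemma 5 gives $d_q(b)\ge\tau(b)/800$ for every positive contraction $b\in\mathcal A$.

Put $\gamma=1/1600$, and write $\tau_2(b)=\tau(b_{11})+\tau(b_{22})$ for $b\in M_2(\mathcal A)$. If $b\in M_2(\mathcal A)$ is a positive contraction, then both diagonal entries are Cuntz below $b$. Hence $d_q(b)\ge\gamma\tau_2(b)$. Applying this to $b^{1/j}$ and letting $j\to\infty$ gives $d_q(b)\ge\gamma d_{\tau_2}(b)$. By (18),
$$q\ge\gamma\tau_2\qquad\text{on }M_2(\mathcal A)_+ .$$

Consequently $(q-\gamma\tau)/(1-\gamma)$ is again a normalized 2-quasitrace. By induction, for every $j$ there is a normalized 2-quasitrace $q_j$ with
$$q=\big(1-(1-\gamma)^j\big)\tau+(1-\gamma)^jq_j .$$
Since $0\le q_j(b)\le\|b\|$ for $b\in\mathcal A_+$, letting $j\to\infty$ gives $q=\tau$. ∎
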